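\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Lag}{\mathrm{Lag}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\tw}{\mathrm{tw}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}

\begin{document}
\title{Localization for actions of prime order in Floer cohomology}
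\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a group of prime order $p$ act on an exact symplectic manifold, preserving two exact Lagrangian submanifolds. We prove a localization theorem for their Floer cohomology, with no assumption on the normal bundle of the fixed locus. Its target is twisted by Euler classes. The Smith inequality follows under a mod $p$ homological condition on the normal polarization, which for $p=2$ is sharp for untwisted localization. We apply this to the knot Floer homology of cyclic branched covers.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime, $G=\Z/p$ and $k=\F_p$. When $G$ acts on a closed manifold, Smith's inequality bounds the total dimension of the cohomology of the fixed point set, over $k$, by that of the manifold. The inequality is explained by localization: equivariant cohomology sees only the fixed points once a generator $q$ of $H^2(G;k)$ is inverted. Seidel and Smith \cite{SS} proved versions of both statements for Lagrangian Floer cohomology, for $p=2$ and in the presence of a stable normal trivialization. They showed that some assumption is needed, and proposed that in general localization should hold after twisting by characteristic classes \cite[Remark 22]{SS}. We prove such a theorem for all primes, and give a homological criterion for the twisting to disappear.

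We work in the setting of \cite{SS}, recalled in Section \ref{sec:setup}. Thus $G$ acts on an exact symplectic manifold $M$, convex at infinity, and preserves exact Lagrangian submanifolds $L_0,L_1$. Floer cohomology has coefficients in $k$, so for odd $p$ we assume that invariant coherent orientations are given. Let $P$ be the space of paths in $M^G$ from $L_0^G$ to $L_1^G$. The normal bundles determine the \emph{normal polarization}
\[
\nu:P\longrightarrow \Lag,
\]
where $\Lag$ is $U/O$ for $p=2$, and $U^{(p-1)/2}$ for odd $p$. Let $\nu_\Delta$ be the normal polarization of the diagonal in $(M^G)^p$, for the cyclic permutation action. For $p=2$, this is the tangent polarization of the fixed locus.

Call a map $P\to\Lag$ \emph{homologically trivial} if it becomes nullhomotopic after composition with some map $P'\to P$ which is onto on $H_*(-;k)$.

\begin{theorem}\label{th:smith}
Suppose that on each component of $P$, either $\nu$ or $\nu-\nu_\Delta$ is homologically trivial. Then
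\[
\dim HF(L_0,L_1)\ \geq\ \dim HF(L_0^G,L_1^G).
\]
\end{theorem}

Since \cite{SS}, the inequality has been extended in three directions. For $p=2$, Large \cite{Large} proved it given a stable tangent-normal isomorphism, and Alishahi, Hendricks and Mak \cite{AHM} proved it given a stable normal real polarization. For odd $p$, Bao, Lawson and Mak \cite{BLM} proved it given an equivariant stable normal trivialization. The need to combine these extensions is pointed out in \cite[Remark 1.7]{AHM}.

Each of those hypotheses makes $\nu$ or $\nu-\nu_\Delta$ nullhomotopic, so Theorem \ref{th:smith} contains all of these inequalities. Its hypothesis is weaker than that for every $p$. If $p$ is odd and $H^{\mathrm{odd}}(P;k)=0$, every class is homologically trivial. The same is true if $p=2$ and $P\simeq S^n$ with $n\geq 10$, although $\pi_n(U/O)$ is often nonzero (see Section \ref{sec:examples}).

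We deduce Theorem \ref{th:smith} from a statement which needs no hypothesis on $\nu$. Write $HF_G$ for equivariant Floer cohomology, which is a module over $k[[q]]$.

\begin{theorem}\label{th:loc}
There is a $k[[q]]$-linear map
\[
HF_G(L_0,L_1)\longrightarrow HF_{\tw}(L_0^G,L_1^G)
\]
with finite-dimensional kernel and cokernel. The target is the Floer cohomology of the fixed locus, twisted by the equivariant Euler classes of bundles representing minus the normal index. After inverting $q$, it depends on the normal data only through the homotopy class of $\nu$.
\end{theorem}

For $p=2$, this is the twisting by Stiefel--Whitney classes proposed in \cite{SS}. In that case, Large \cite{Large} has already constructed a localization map to a twisted theory, defined analytically in the manner of \cite{KM}. We neither use his construction nor compare it with ours.

The geometric input is that equivariant transversality can always be achieved, provided that the Hamiltonian is allowed to be large (Proposition \ref{pr:trans}). Changing the normal index at fixed generators has precedents in the stabilizations of \cite{BL,BLM}. Once the moduli spaces are $G$-manifolds, we apply a chain-level form of the Atiyah--Bott formula to their fundamental chains, organized as in the work of Barraud and Cornea \cite{BC}. For a homotopy-theoretic treatment of fixed points of flow categories, see \cite{Rez}. The comparison with the diagonal is an idea of Large.

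The next result shows how far the hypothesis of Theorem \ref{th:smith} is needed. Let $\rk$ denote rank over $k[[q]]$, normalized so that the equivariant cohomology of a point has rank one.

\begin{theorem}\label{th:sharp}
\textup{(a)} For every $p$, there is an example in which $M$, $L_0$, $L_1$ and $P$ are simply connected and $c_1(M)=0$, but $HF(L_0,L_1)=0$ and $HF(L_0^G,L_1^G)\cong H^*(S^3;k)$.

\textup{(b)} Let $p=2$, and let $Z$ be a closed connected manifold. Every class in $[Z,U/O]$ is the normal polarization of an example whose fixed locus is $(T^*Z,Z,Z)$. In any example with that fixed locus, $\rk HF_G(L_0,L_1)\leq \dim H^*(Z;k)$, with equality if and only if $\nu$ is homologically trivial.
\end{theorem}

Part (b) concerns localization. We do not claim that the Smith inequality itself fails for every class which is not homologically trivial, nor do we prove necessity for odd $p$.

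Finally, we give an application. Let $\Sigma_n(K)$ be the $n$-fold cyclic branched cover of a knot $K\subset S^3$, and $K_n$ the lift of $K$.

\begin{corollary}\label{co:knots}
For every odd prime $p$ and every $r\geq 1$,
\[
\dim \widehat{HFK}(\Sigma_{p^r}(K),K_{p^r};\F_p)\ \geq\ \dim\widehat{HFK}(S^3,K;\F_p).
\]
\end{corollary}

The corresponding result for $p=2$ is due to Hendricks \cite{Hen} and Large \cite{Large}. An extension to odd primes is anticipated in \cite{BLM}.

\section{Flow categories}

\subsection{Equivariant cohomology with coefficients}
Complexes are over $k$. Unless a finer grading is mentioned, they are $\Z/2$-graded for odd $p$ and ungraded for $p=2$. For a $G$-complex $A$, let $A^{hG}=\prod_j C^j(G;A)$ be the group cochain complex, and $H_G(A)$ its cohomology. This construction preserves quasi-isomorphisms and, through the cup product, algebra and module structures. The $k[[q]]$-module $H_G(k)$ is free of rank two, so $\rk$ is half the usual rank. Since $\dim H^j(G;H(A))\leq\dim H(A)$, the spectral sequence of the filtration by $j$ gives
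\begin{equation}\label{eq:rank}
\rk H_G(A)\leq \dim H(A)
\end{equation}
when $H(A)$ is finite-dimensional. Equality holds if $G$ acts trivially on $A$. A map of $G$-complexes is a \emph{Tate equivalence} if $H_G$ of its cone is finite-dimensional.

Fix a generator $g\in G$. A real representation, or a $G$-vector bundle over a trivial $G$-space, is \emph{moving} if it has no nonzero invariant vectors. For odd $p$, it then has a unique complex structure for which $g$ is linear with eigenvalues in the upper half-plane. Equivariant maps are complex linear, and we always use the complex orientation. We write $C_*$ for normalized singular chains. If $V$ is moving, the inclusion of the origin
\begin{equation}\label{eq:origin}
k\longrightarrow C_*(V,V\setminus 0)
\end{equation}
is a Tate equivalence, because $G$ acts freely on the unit sphere.

A \emph{flow category} $X$ consists of finitely many objects $x$, with real actions $\cA(x)$, and of compact topological manifolds with boundary $X(x,y)$, which are empty unless $\cA(x)<\cA(y)$. There are associative compositions $X(y,z)\times X(x,y)\to X(x,z)$. These are embeddings whose images have disjoint interiors and make up $\partial X(x,z)$. Components may have different dimensions, and $\ind=\dim+1$ is additive under composition. The group $G$ acts on everything, preserving $\cA$.

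For odd $p$ we also require an orientation. This consists of $\Z/2$-graded lines $o_x$ over $k$, and identifications of the orientation line of $\R\times X(x,y)$, placed in parity $\ind$, with $\Hom(o_x,o_y)$. These must be compatible with $G$ and with composition. Signs are normalized so that $\partial[X(x,z)]=-\sum_y[X(y,z)]\cdot[X(x,y)]$. For $p=2$, put $o_x=k$.

By an \emph{algebra} we mean a direct sum of complexes $\cB=\bigoplus_{\cA(x)<\cA(y)}\cB(x,y)$, with an associative composition and a compatible $G$-action. The basic example is $C_*(X)$. A \emph{module} is a sum $\cL=\bigoplus_x\cL_x$ with compatible actions of $\cB$ and $G$. Morphisms of modules are taken in the derived category, which is unchanged by quasi-isomorphisms of algebras. A morphism is a Tate equivalence if it is one over each $G$-orbit of objects. The module $k$ over $C_*(X)$ has one copy of $k$ at each object, and the action is by the augmentation.

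All our algebras are made of chains, and split according to an additive index. Put $\cB^o=\bigoplus \Hom(o_x,o_y)\otimes\cB(x,y)$, and give a $j$-chain of index $i$ the degree $i-j$. A \emph{Maurer--Cartan element} is an $m\in(\cB^o)^{hG}$ of degree one with $\partial m+m^2=0$. For a module $\cL$, define the $k[[q]]$-module
\[
H(m;\cL)=H\Big(\big(\textstyle\bigoplus_x o_x\otimes\cL_x\big)^{hG},\ \partial+m\Big).
\]
Filtering by action shows that quasi-isomorphisms of modules induce isomorphisms on $H(m;-)$, and that Tate equivalences induce maps with finite-dimensional kernel and cokernel. A \emph{gauge transformation} conjugates $\partial+m$ by $1+b$, where $b\in(\cB^o)^{hG}$ has degree zero. It does not change $H(m;\cL)$.

We call $\cA(y)-\cA(x)$ the \emph{gap} of $\cB(x,y)$. The next two lemmas are standard.

\begin{lemma}\label{le:lift}
If $f:\cB'\to\cB$ is a quasi-isomorphism, every Maurer--Cartan element $m$ for $\cB$ is gauge equivalent to $f(m')$ for a Maurer--Cartan element $m'$.
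\end{lemma}

\begin{proof}
Suppose that $m'$ has been found in gaps less than $\delta$. The part $(m'^2)_\delta$ of gap $\delta$ is a cocycle whose image is exact, so it equals $-\partial m'_\delta$ for some $m'_\delta$. Then $f(m'_\delta)-m_\delta$ is a cocycle. Adding a cocycle to $m'_\delta$ makes it exact, and a gauge transformation of gap $\delta$ removes it.
\end{proof}

Call a Maurer--Cartan element for $C_*(X)$ \emph{fundamental} if its component in $C^0(G;-)$ represents the orientation class in local homology at every interior point.

\begin{lemma}\label{le:fund}
A fundamental element $m_X$ exists, and is unique up to gauge.
\end{lemma}

\begin{proof}
Induct on the gap. Let $Y$ be the union of the $d$-dimensional components of a given gap. There is no homology above the top dimension. Hence the cohomology of $C_*(Y)^{hG}$ and $C_*(Y,\partial Y)^{hG}$ in degree one, and of $C_*(\partial Y)^{hG}$ in degree two, is the invariant part of $H_d(Y)$, $H_d(Y,\partial Y)$ and $H_{d-1}(\partial Y)$, respectively.

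The products of the previously chosen elements form a cocycle representing $-[\partial Y]$, as one sees at interior points of the faces. Choose a representative of $[Y,\partial Y]$, and correct it by an element of $C_*(\partial Y)^{hG}$ to solve the Maurer--Cartan equation.

Two solutions which agree in smaller gaps differ by a cocycle that vanishes in $H_d(Y,\partial Y)$. Since $H_d(Y)$ injects into that group, the difference is exact, and a gauge transformation removes it.
\end{proof}

On the module $k$, the element $m_X$ acts by counting isolated points. So $H(m_X;k)$ is $H_G$ of the usual cochain complex of $X$.

\subsection{Euler twists}
A \emph{Thom algebra} is an algebra $\cB=\bigoplus_w\cB^w$ with an additive weight $w\geq0$, even if $p$ is odd, such that $H_j(\cB^w)=0$ for $j<w$. It comes with an invariant multiplicative functional $\vartheta$ on $\bigoplus_w H_w(\cB^w)$. Let $\cB^+$ be spanned by the $w$-cycles and the chains of dimension greater than $w$ in each $\cB^w$. This is a quasi-isomorphic subalgebra, and $\vartheta$ makes $k$ a module over it. Let $k_{\cB}$ be the corresponding $\cB$-module. Tensor products of algebras and of modules are taken separately for each pair of objects and each object, respectively.

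\begin{lemma}\label{le:thom}
\textup{(a)} A map $\cB'\to\cB$ preserving $w$ and $\vartheta$ pulls $k_\cB$ back to $k_{\cB'}$.

\textup{(b)} $k_{\cB\otimes\cB'}\cong k_\cB\otimes k_{\cB'}$.

\textup{(c)} Let $\cM=\bigoplus\cM^w$ be a module with compatible weights and dimensions, and $H_j(\cM^w)=0$ for $j<w$. Any invariant functional on $\bigoplus H_w(\cM^w)$ compatible with $\vartheta$ is induced by a morphism $\cM\to k_\cB$.
\end{lemma}

\begin{proof}
In (a), the map sends $\cB'^+$ to $\cB^+$. In (b), both sides restrict to $k$ on the quasi-isomorphic subalgebra $\cB^+\otimes\cB'^+$. In (c), define $\cM^+$ like $\cB^+$. The functional is then a map of $\cB^+$-modules $\cM^+\to k$.
\end{proof}

Now let $F$ be a flow category with trivial $G$-action. A \emph{bundle system} $E$ consists of moving bundles $E(x,y)\to F(x,y)$, with associative isomorphisms $E(y,z)\oplus E(x,y)\cong E(x,z)$ over the faces. Then $\Th(E)=C_*(E,E\setminus0)$ is a Thom algebra, with the rank as weight and the Thom class as $\vartheta$. The \emph{Euler twist} $\cE(E)$ is the pullback of $k_{\Th(E)}$ along the zero section $C_*(F)\to\Th(E)$.

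A cycle in $F(x,y)$ acts on $\cE(E)$ by its pairing with the equivariant Euler class of $E$. For $p=2$ and rank $r$, that class is $\sum_i w_i(E)q^{(r-i)/2}$, where $q^{1/2}$ generates $H^1(G;k)$. The construction above takes the place of the compatible Stiefel--Whitney cocycles envisaged in \cite[Remark 22]{SS}.

More generally, a \emph{twist} is a $C_*(F)$-module which at each object is quasi-isomorphic to the $G$-complex $k$. Twists can be tensored, using the Alexander--Whitney diagonal. Write $\cL\sim\cL'$ if two twists are connected by a chain of Tate equivalences of twists. This relation is compatible with tensor products, and preserves $\rk H(m_F;\cL)$.

Fix finitely many \emph{levels} $a\in\R$, different from all $\cA(x)$, and moving representations $V_a$. Put
\[
V(x,y)=\bigoplus_{\cA(x)<a<\cA(y)}V_a,\qquad V_x=\bigoplus_{a<\cA(x)}V_a,\qquad \cS_x=C_*(V_x,V_x\setminus0).
\]
We call $V$ a \emph{trivial system}. By Lemma \ref{le:thom}(c), $\cS\cong k_{\Th(V)}$. The maps \eqref{eq:origin} form a map of $C_*(F)$-modules, so
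\begin{equation}\label{eq:trivial}
\cE(V)\sim k.
\end{equation}

\begin{lemma}\label{le:whitney}
Let $\eta$ and $E$ be bundle systems. The pullback of $k_{\Th(\eta\oplus E)}$ to $\Th(E)$ is isomorphic to the pullback of $\cE(\eta)\otimes k_{\Th(E)}$ under the diagonal $\Th(E)\to C_*(F)\otimes\Th(E)$. In particular, $\cE(\eta\oplus E)\cong\cE(\eta)\otimes\cE(E)$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the quotient of $C_*(\eta\oplus E)$ by $C_*((\eta\setminus0)\oplus E)+C_*(\eta\oplus(E\setminus0))$. By excision, it is a Thom algebra quasi-isomorphic to $\Th(\eta\oplus E)$. The diagonal maps it to $\Th(\eta)\otimes\Th(E)$, preserving Thom classes. By Lemma \ref{le:thom}(a,b), the modules $k_{\Th(\eta\oplus E)}$ and $k_{\Th(\eta)}\otimes k_{\Th(E)}$ both pull back to $k_\Theta$. Now pull back along $\Th(E)\to\Theta$.
\end{proof}

\subsection{The localization map}
Let $X$ be a flow category whose fixed sets form a flow category $F$, with the fixed objects as its objects. Let $V$ be a trivial system, and $E\subset V$ a subsystem over $F$ with orthogonal complement $\eta$. Suppose that we have continuous equivariant maps $\ev:X(x,y)\to V(x,y)$, taking composition to direct sum, with the following properties.
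\begin{itemize}
\item[(i)] $\ev^{-1}(0)=F$.
\item[(ii)] If $u_n\in X\setminus F$ converge to $u\in F$, all limit points of $\ev(u_n)/|\ev(u_n)|$ lie in $E_u$.
\item[(iii)] The interior of $X$ is a smooth $G$-manifold, and its fixed set is the interior of $F$. The map $\ev$ is smooth there, and its derivative identifies the normal bundle of $F$ with $E$.
\end{itemize}
Orient $F$ using the orientations of $X$ and $E$.

\begin{proposition}\label{pr:loc}
There is a $k[[q]]$-linear map $H(m_X;k)\to H(m_F;\cE(\eta))$ with finite-dimensional kernel and cokernel.
\end{proposition}

\begin{proof}
For $\lambda\in[0,1]$, let $\cS^\lambda$ be $\cS$ with the $C_*(X)$-module structure induced by $u\cdot v=(v,\lambda\,\ev(u))$. All these modules include quasi-isomorphically into the one formed by the chains on $[0,1]\times(V_x,V_x\setminus0)$. Hence \eqref{eq:origin} gives a Tate equivalence $k\to\cS^0\cong\cS^1$. By (i), the action on $\cS^1$ factors through $C_*(X,X\setminus F)$. The non-fixed objects therefore contribute a finite-dimensional direct summand to $H(m_X;\cS^1)$. It remains to identify the complementary summand with $H(m_F;\cE(\eta))$.

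We construct $G$-invariant retractions $r$ from neighbourhoods of $F(x,y)$ onto $F(x,y)$, compatible with composition near $F$, by induction on the gap. The previous steps prescribe $r$ on the part of $\partial X(x,y)$ near $F$. It extends to a neighbourhood in $X(x,y)/G$ because $F(x,y)$ is an absolute neighbourhood retract. Shrink the domains, in order of decreasing gap. This gives invariant open neighbourhoods $\Omega(x,y)$, closed under composition, on which $r$ respects composition and the index of $X$.

Let $\pi_u$ be orthogonal projection to $E_u$, and define
\[
\rho:\Omega\longrightarrow E,\qquad \rho(u)=\big(r(u),\pi_{r(u)}\ev(u)\big).
\]
By (ii) and compactness, we may take $\Omega$ so small that $\pi_{r(u)}\ev(u)\neq0$ for $u\notin F$. The segment from $\ev(u)$ to its projection then avoids zero. The homotopy argument used above shows that $\cS^1$, restricted to $C_*(\Omega,\Omega\setminus F)$, is the pullback under $\rho$ of the $\Th(E)$-module $\cS$. Consider the maps of algebras
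\begin{multline*}
C_*(X)\to C_*(X,X\setminus F)\xleftarrow{\simeq}C_*(\Omega,\Omega\setminus F)\xrightarrow{\rho}\Th(E)\\
\to C_*(F)\otimes\Th(E)\xleftarrow{\simeq}C_*(F)\otimes\Th(E)^+\xrightarrow{1\otimes\vartheta}C_*(F).
\end{multline*}
By Lemma \ref{le:whitney}, $\cS$ is pulled back from the module $\cE(\eta)\otimes k_{\Th(E)}$ over the fifth algebra. Over the sixth algebra, that module is the pullback of $\cE(\eta)$ from the last one. Transport $m_X$ along the diagram, using Lemma \ref{le:lift}. We get a Maurer--Cartan element $m'$ for $C_*(F)$, and the summand in question is $H(m';\cE(\eta))$.

By Lemma \ref{le:fund}, it suffices to show that $m'$ is fundamental. Fix an interior point $u\in F$. Each algebra in the diagram maps to its version localized at $u$, such as $C_*(X,X\setminus u)$ or $C_*(F,F\setminus u)\otimes\Th(E)$. All products vanish there. So a Maurer--Cartan element has a local homology class at $u$, which is natural and gauge invariant.

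By (iii), in a chart $F\times E_u$ near $u$ we have $\rho(f,v)=(r(f,v),v+o(|v|))$, with $r(f,0)=f$. The linear homotopy from $\rho$ to the identity sends no other nearby point to $u$. Hence $\rho$ has local degree one. The last three arrows induce the Thom isomorphism, so the local class of $m'$ is the orientation class of $F$.
\end{proof}

\section{Floer cohomology}

\subsection{Basic setup}\label{sec:setup}
As in \cite[Section 3.1]{SS}, let $(M,d\theta)$ carry a compatible almost complex structure $I$, and let $L_0,L_1$ be exact Lagrangian submanifolds with compact intersection. Convexity means that there is an exhaustion of $M$ by relatively compact open sets $U_j$, such that compact $I$-holomorphic curves with boundary in $L_0\cup L_1\cup U_j$ lie in $U_{j+1}$. The action of $G$ preserves $\theta$, $I$, $L_0$ and $L_1$.

Floer data $(H,J)$ consist of a compactly supported time-dependent Hamiltonian, and a compactly supported time-dependent perturbation of $I$. Generators are Hamiltonian chords from $L_0$ to $L_1$. Trajectories are solutions of $\partial_su+J(\partial_tu-X_H)=0$ on $\R\times[0,1]$, and the action $\cA$ increases along them. The data are \emph{regular} if all chords are nondegenerate and all linearized operators are onto. In that case, the compactified trajectory spaces are topological manifolds with corners, whose faces are the products of smaller trajectory spaces \cite[Appendix A]{BC}. They therefore form a flow category.

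For odd $p$, we assume that the determinant lines of all strips, holomorphic or not, are oriented compatibly with gluing and with $G$. Relative Pin structures provide such orientations; see \cite{BLM}. The normal operators along fixed strips are complex linear, so the fixed locus inherits coherent orientations, which are the ones we use. If the Floer complex is not $\Z/2$-graded, replace each generator by two, one of each parity, and let a strip change the parity by its index. This doubles all dimensions and does not affect the arguments.

For invariant regular data, put $HF_G(L_0,L_1)=H_G(CF(L_0,L_1))$. This is the result of using a constant family of data in the Borel construction of \cite[Section 3.2]{SS}, so it agrees with the usual definition.

\subsection{The normal polarization}
For a moving representation $W_\R$, put $W=W_\R\otimes\C$. Let $\Lag(W)$ be the space of invariant Lagrangian subspaces, based at $iW_\R$, and let $\Lag$ be the colimit over all $W_\R$. Direct sum makes $[P,\Lag]$ an abelian group. Complex conjugation gives the inverse, since $\Lambda\oplus\Lambda\subset W\oplus\overline W$ can be rotated to the diagonal, naturally in $\Lambda$.

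Let $N$ be the normal bundle of $M^G$, and $NL_j$ that of $L_j^G$ in $L_j$. Choose a $G$-bundle $C$ on $L_0^G$ and a trivialization $NL_0\oplus C\cong W_\R$. For $y\in P$, parallel transport with respect to an invariant unitary connection identifies $y^*N\oplus(C_{y(0)}\otimes\C)$ with $[0,1]\times W$. The subspace $(NL_1)_{y(1)}\oplus iC_{y(0)}$ then defines $\nu(y)\in\Lag(W)$. For $p=2$, this is the class discussed in \cite[Section 3.4]{SS}, following \cite{CJS}.

\subsection{Equivariant transversality}

\begin{proposition}\label{pr:trans}
Any regular Floer data on $M^G$ extend to $G$-invariant regular Floer data on $M$.
\end{proposition}

\begin{proof}
Start with any invariant extension $(H,J)$. Along a fixed strip $u$, the linearized operator splits as $D_u^{\inv}\oplus\bigoplus_\sigma D_u^\sigma$, where $\sigma$ runs over the irreducible real representations occurring in $N$. The first summand is onto by assumption. At a fixed chord $x$, each $D_u^\sigma$ has a selfadjoint asymptotic operator, whose spectrum is discrete and unbounded in both directions.

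Distinct chords have disjoint graphs in $[0,1]\times M$. We can therefore add to $H$ an invariant function which vanishes to first order along $M^G$, and whose normal Hessian along each fixed chord $x$ is any prescribed multiple $c_x$ of the metric. This shifts the normal asymptotic operators at $x$ by a constant. As $c_y$ tends to infinity in the appropriate direction, spectral flow makes $\ind D_u^\sigma$ tend to $+\infty$ for all strips ending at $y$. By compactness, only finitely many indices occur among the fixed trajectories. Choosing the $c_y$ in order of increasing action, we can make all fixed chords nondegenerate, and arrange that
\begin{equation}\label{eq:index}
\ind D_u^\sigma>\ind D_u^{\inv}
\end{equation}
for all $\sigma$ and all nonconstant fixed trajectories $u$. The other chords avoid $M^G$. An invariant perturbation of $H$, supported where the action is free, makes them nondegenerate.

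Now vary $J$ among invariant structures with the same restriction to $TM|M^G$. For generic such $J$, all non-fixed trajectories are regular. This is \cite[Proposition 5.13]{KS} for $p=2$, and the same proof applies to any prime. Indeed, the argument of \cite[Theorem 4.3]{FHS} gives a regular point $(s,t)$ of $u$ with $u(s,t)\notin g^ju(\R,t)$ for all $g^j\neq1$, unless some such $g^ju$ is a translate of $u$. Since $g$ has finite order, the translation would be trivial, and $u$ would be fixed.

It remains to treat $D_u^\sigma$. An infinitesimal variation $Y$ of $J$, vanishing along $M^G$, changes it by the term $\xi\mapsto(\nabla_\xi Y)v$, where $v=\partial_tu-X_H$. At a point where $v\neq0$, this term can be any equivariant real linear endomorphism $R$ of $N$. To see this, let $\nabla_\xi Y$ be the symmetric antilinear map
\[
w\longmapsto |v|^{-2}\big(\overline{\langle w,v\rangle}\,R\xi+\overline{\langle w,R\xi\rangle}\,v\big).
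\]
Such endomorphisms act transitively on the nonzero vectors of an isotypic summand.

Let $\xi\in\ker D_u^\sigma$ and $\chi\in\ker(D_u^\sigma)^*$ be nonzero. By unique continuation and \cite[Theorem 4.3]{FHS}, there is an interior point $(s,t)$ where $\xi,\chi,v$ are all nonzero, and such that $u(s,t)\neq u(s',t)$ for all other $s'\in[-\infty,\infty]$. A suitable variation supported near $(t,u(s,t))$ then has $\int\langle\chi,(\nabla_\xi Y)v\rangle\neq0$. Thus the space of triples $(J,u,\chi)$, with $0\neq\chi\in\ker(D_u^\sigma)^*$, is cut out transversally. By Sard--Smale, its fibre over a generic $J$ is a manifold of dimension $\ind D_u^{\inv}-\ind D_u^\sigma$. It is empty by \eqref{eq:index}.
\end{proof}

\subsection{The localization map}\label{sec:floerloc}
Fix such data, and let $X$ be the resulting flow category. An element of finite order cannot act on a nonconstant trajectory by a nontrivial translation. Hence the fixed sets of $X$ form the flow category $F$ of $M^G$. Let $D_u=\bigoplus_\sigma D_u^\sigma$ be the normal operator. For broken $u$, we take the direct sum over the pieces. By linear gluing, the spaces $E_u=\ker D_u$ form a bundle system over $F$.

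\begin{lemma}\label{le:ev}
There are a trivial system $V$, an embedding $E\subset V$, and maps $\ev$ satisfying \textup{(i)--(iii)}.
\end{lemma}

\begin{proof}
Embed $M$ equivariantly in a representation, and project away from the invariant subspace. This gives an equivariant map $\phi$ from $M$ to a moving representation $W_0$, with $\phi^{-1}(0)=M^G$ and $d\phi$ injective on $N$. Put one level between any two consecutive action values of chords. A possibly broken trajectory $u$ has a unique slice $u_a=u(s_a,\cdot)$ at each level $a$ that it crosses. Define
\[
\ev(u)=(\phi\circ u_a)_a\in\bigoplus_aL^2([0,1],W_0).
\]
Every piece of $u$ crosses a level. If that slice lies in $M^G$, then the piece and its image under $g$ agree along a segment, hence everywhere by unique continuation. This proves (i). In the same way, $\xi\mapsto(d\phi(\xi_a))_a$ embeds $E_u$. On the interior, this map is the normal derivative of $\ev$, which proves (iii).

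Let $u_n\in X\setminus F$ converge to $u\in F$. Write $gu_n=\exp_{u_n}(\zeta_n)$, using invariant metrics for which $L_t$ is totally geodesic at $t=0,1$. Then $\zeta_n\neq0$ and $\|\zeta_n\|_\infty\to0$. As the difference of two solutions, $\zeta_n$ satisfies a linear Cauchy--Riemann equation, whose coefficients converge locally to those of the linearized equation at $u$.

By elliptic estimates, a subsequence of $\zeta_n/\|\zeta_n\|_\infty$ converges locally, on each piece of $u$, to a bounded solution of the linearized equation. That solution decays at the ends by nondegeneracy. It is normal to $M^G$, since $u_n$ and $gu_n$ have the same projection to $M^G$. So we obtain an element $\zeta\in E_u$.

We claim that $\zeta\neq0$. Otherwise, the points where $|\zeta_n|$ is maximal would escape into the necks or the ends. Centering there would give a nonzero bounded solution along the constant strip at a nondegenerate chord, which is impossible. Finally,
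\[
(g-1)\phi(u_n)=d\phi(\zeta_n)+o(\|\zeta_n\|_\infty),
\]
and $g-1$ is invertible on $W_0$. Hence $\ev(u_n)/\|\zeta_n\|_\infty$ converges to the image of $(g-1)^{-1}\zeta$, which is nonzero. This proves (ii).

The same argument shows that the unit vectors $\ev(u)/|\ev(u)|$, for $u\notin F$, form a relatively compact set. So do the unit vectors in $E$. Take $V_a\subset L^2([0,1],W_0)$ invariant, finite-dimensional, and so large that the projections of all these vectors have norm at least $1/2$. Projection to $V$ preserves (i)--(iii).
\end{proof}

Let $\eta$ be the complement of $E$ in $V$, and define
\[
HF_{\tw}(L_0^G,L_1^G)=H(m_F;\cE(\eta)).
\]
Proposition \ref{pr:loc} now gives the map in Theorem \ref{th:loc}. The last assertion of that theorem will follow from \eqref{eq:compare}.

\subsection{Removing the twist}
A \emph{linear family} $D$ consists of a smooth map $\Lambda:P\to\Lag(W)$, its polarization, and equivariant operators
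\[
D_u=\partial_s+i\partial_t+B_u(s,t)
\]
for the fixed trajectories $u$. They act on $W$-valued functions with boundary values in $W_\R$ at $t=0$, and in $\Lambda(u(s,\cdot))$ at $t=1$. We require $B_u$ to be compatible with translation and continuous in $u$, also under breaking. At each chord $x$, it must converge to a symmetric $B_x(t)$ such that $i\partial_t+B_x$ is invertible.

The normal operators give a family with polarization $\nu$, after adding the invertible operator $\nabla_s+i\partial_t$ on $C\otimes\C$. Families can be added. Each has a conjugate $\overline D=(\overline\Lambda,-\overline B)$, with the opposite polarization.

We use the action $a$ as a coordinate in place of $s$. Then $\partial_s=h\partial_a$, where $h=da/ds$ vanishes exactly at the ends and breaking points. Choose $\alpha$ below all action values of fixed chords. Choose one small interval, called a \emph{window}, between any two consecutive such values, and one between $\alpha$ and the lowest of them.

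A \emph{stabilization} $V$ assigns to each window a finite-dimensional invariant space of continuous $W$-valued functions of $(a,t)$, supported over that window. Consider the operators $(\xi,v)\mapsto D_u\xi+v$, with $v$ taken from the windows crossed by $u$. By unique continuation for the adjoint, and compactness, they are all onto if $V$ is large. Their kernels form a bundle system $E(D,V)$.

For $V\subset V'$, taking orthogonal complements for the $L^2$ product on the windows gives $E(D,V')\cong E(D,V)\oplus V'/V$. By Lemma \ref{le:whitney} and \eqref{eq:trivial}, the twist
\[
\cE(D)=\cE(E(D,V))
\]
is well-defined up to $\sim$, and $\cE(D\oplus D')\sim\cE(D)\otimes\cE(D')$. For the normal family we can take $V=0$, so $\cE(D)=\cE(E)$.

Next we need a model for the homotopy fibre of $\Lambda$. Let $W\subset W^1\subset W^2\subset\cdots$ exhaust all moving representations, and extend $D$ by $\partial_s+i\partial_t$ with boundary conditions $(\R,i\R)$ on the new summands. Let $\tilde P^n$ be the space of pairs $(y,U)$, where $y\in P$ and $U(t)$ is a $C^1$ path of equivariant unitary maps of $W^n$, with $U(0)=1$ and $U(1)iW^n_\R=\Lambda(y)$. The union $\tilde P$ is a principal bundle over $P$, with group $\Gamma\simeq\Omega\Lag$. The class of $\Lambda$ is homologically trivial exactly when $H_*(\tilde P;k)\to H_*(P;k)$ is onto.

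Define parallel transport along a path $y(s)$ by $\partial_sU=tY(s)U$. Here $Y(s)$ is the infinitesimal unitary map which induces $\partial_s\Lambda(y(s))$ and is orthogonal to the stabilizer of $\Lambda(y(s))$. By uniform exponential decay on necks, transport along trajectories is continuous under breaking. The chains on the fibres of $\tilde P$ over the chords therefore form a $C_*(F)$-module.

\begin{lemma}\label{le:cap}
There are stabilizations $V^n$ and an increasing sequence of $C_*(F)$-modules $\cC^n=C_*(Q^n)$, with trivial $G$-action and union $\cC$, such that:

\textup{(a)} $\cC$ is quasi-isomorphic to the module of chains on the fibres of $\tilde P$. There is a module map $\cC\to C_*(\tilde P)$, where $C_*(F)$ acts on the target by the augmentation, which at each object is homotopic to the inclusion of the fibre.

\textup{(b)} There are morphisms $\cC^n\to\cE(E(D,V^n))$. At $y$, they are given by the equivariant Euler class of a bundle $K\to Q^n_y$. This bundle represents $V^n_y$ plus the index of a family of Cauchy--Riemann operators.
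\end{lemma}

\begin{proof}
A \emph{model operator} on $[\alpha,\cA(y)]$ is a pair $(h,B)$ as follows.
\begin{itemize}
\item The function $h\geq0$ is continuous. It vanishes at the endpoints, and otherwise only at action values of chords. Near each zero, $1/h$ is non-integrable on each side lying in the interval.
\item $B(a,t)$ is a continuous family of equivariant real endomorphisms of $W^n$. At the zeros of $h$, the operator $i\partial_t+B(a,\cdot)$ is symmetric and invertible for the boundary conditions $(W^n_\R,iW^n_\R)$.
\end{itemize}
On each interval where $h>0$, the substitution $ds=da/h$ turns $h\partial_a+i\partial_t+B$ into a Fredholm operator on a strip. We take the direct sum of these.

Give model operators the uniform topology. Convergence then means local convergence on each piece, together with uniform closeness to invertible translation-invariant operators on the necks. So the usual linear gluing theorem applies (see \cite{FH}). It says that surjectivity, also after stabilization, is an open condition, and that the kernels form a vector bundle over that open set. The kernels are topologized by restriction to the windows.

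Let $\hat Q^n_y$ be the space of triples $(\gamma,h,B)$. Here $\gamma:[\alpha,\cA(y)]\to\tilde P^n$ is a continuous path ending at a point $(y,U)$, and $(h,B)$ is a model operator with
\[
B(\alpha,\cdot)=0,\qquad B(\cA(y),\cdot)=U^{-1}B_yU+iU^{-1}\partial_tU.
\]
A trajectory $u\in F(y,z)$ acts as follows. Extend $\gamma$ by parallel transport $U(a,t)$ along $u$, and extend $(h,B)$ by the operator $U^{-1}D_uU$, which has constant boundary conditions. This action is continuous and associative. It commutes with the endpoint map to the fibre, and leaves $\gamma(\alpha)$ unchanged.

The endpoint map is a homotopy equivalence. First add to $h$ a growing multiple of a bump function, which is supported in the interior and positive at the interior action values. Once $h$ has no interior zeros, the conditions on $B$ and on $1/h$ are convex. Finally, contract $\gamma$ to its endpoint.

Choose increasing stabilizations $V^n$, with values in $W^n$, whose union is dense in $L^2$ on each window. Stabilize $(\gamma,h,B)$ by the functions $U(a,t)^{-1}v(a,t)$, where $U$ is the second component of $\gamma$. Let $Q^n_y\subset\hat Q^n_y$ be the open set where the result is onto, and let $K$ be the kernel bundle. These sets increase with $n$. By unique continuation, each compact subset of $\hat Q^n_y$ lies in some $Q^{n'}_y$. Thus $\cC=\bigcup_nC_*(\hat Q^n)$, and (a) holds with the map $\gamma(\alpha)$.

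We keep only those $n$ for which $E(D,V^n)$ is defined. Then $Q^n$ is preserved by $F$. The action is covered by associative isomorphisms $E(D,V^n)\oplus K\cong K$, because the kernel of a broken operator is the sum of the kernels of its pieces. So $C_*(K,K\setminus0)$ is a module over $\Th(E(D,V^n))$. Apply Lemma \ref{le:thom}(c) to its Thom class, and compose with the zero section. This gives (b).
\end{proof}

The category $F$ splits according to the components of $P$. We now work over one component $P_0$.

\begin{proposition}\label{pr:untwist}
If the polarization of $D$ is homologically trivial on $P_0$, then $\cE(D)\sim k$ over $P_0$.
\end{proposition}

\begin{proof}
The group $\pi_1\Lag$ is free abelian, and $\Lambda_*:H_1(P_0;\Z)\to\pi_1\Lag$ kills the image of $H_1(\tilde P|P_0;\Z)$. If $\Lambda_*$ were nonzero, its image would have a quotient $k$, contradicting surjectivity on $H_1(-;k)$. So $\tilde P|P_0$ is a disjoint union of copies of a principal bundle $\tilde P_0$ for the identity component $\Gamma_0$. That group is homotopy equivalent to $BO$ or to $BU^{(p-1)/2}$.

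The homology Serre spectral sequence of $\tilde P_0$ is a module over $H_*(\Gamma_0)$, and its second page is generated by the bottom row. That row survives by hypothesis, so the spectral sequence degenerates. Hence there are cocycles $c_0=1,c_1,\dots$ on $\tilde P_0$ which restrict to a homogeneous basis for the cohomology of each fibre.

Let $\cC_0\subset\cC$ be the summand corresponding to $\tilde P_0$. By Lemma \ref{le:cap}(a), the $c_j$ define a quasi-isomorphism from $\cC_0$ to a direct sum of shifted copies of $k$. In the derived category of $\Z$-graded modules without $G$-action, we therefore get a morphism $k\to\cC_0$ which is an isomorphism on $H_0$.

In that category, any module with finite-dimensional homology has a finite free resolution. Indeed, we can kill its homology by attaching free modules in order of increasing action, and each $H_*(F(x,y))$ is finite-dimensional. Our morphism therefore factors through $\cC_0\cap\cC^n$ for some $n$. Compose it with the morphism of Lemma \ref{le:cap}(b), to get
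\[
k\longrightarrow\cE(E(D,V^n)).
\]
The index is constant on the connected fibres of $\tilde P_0$, so all the relevant fibres of $K$ at a given object are isomorphic representations. At that object, our morphism is the Euler class \eqref{eq:origin} of this representation. It is therefore a Tate equivalence.
\end{proof}

\subsection{The Smith inequality}
Let $D$ be the normal family. Since $\eta\oplus E=V$, we have $\cE(\eta)\otimes\cE(D)\sim k$. Let $D'$ be any linear family whose polarization differs from $\nu$ by a class that is homologically trivial on $P_0$. Proposition \ref{pr:untwist}, applied to $D\oplus\overline{D'}$, gives
\begin{equation}\label{eq:compare}
\cE(\eta)\ \sim\ \cE(\eta)\otimes\cE(D)\otimes\cE(\overline{D'})\ \sim\ \cE(\overline{D'})
\end{equation}
over $P_0$. In particular, this completes the proof of Theorem \ref{th:loc}.

\begin{proof}[Proof of Theorem \ref{th:smith}]
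By \eqref{eq:rank} and Theorem \ref{th:loc},
\[
\dim HF(L_0,L_1)\geq\rk H(m_F;\cE(\eta)).
\]
Let $A$ be the summand of $CF(L_0^G,L_1^G)$ belonging to $P_0$. It suffices to show that $P_0$ contributes $\dim H(A)$ to the right hand side. If $\nu$ is homologically trivial on $P_0$, take $D'=0$ in \eqref{eq:compare}. The contribution is then $\rk H_G(A)=\dim H(A)$.

Otherwise, consider $(M^G)^p$ with the product Lagrangians and product Floer data, and restrict to the component $P_0^p$. Trajectories are tuples of trajectories in $M^G$, so compactness and regularity hold, and Section \ref{sec:floerloc} applies. The fixed flow category is again $F$, with the action rescaled. The normal family $D'$ has polarization $\nu_\Delta$. If $\eta'$ is the corresponding complement, \eqref{eq:compare} gives $\cE(\eta)\sim\cE(\overline{D'})\sim\cE(\eta')$. By Proposition \ref{pr:loc}, the contribution of $P_0$ is $\rk H_G(A^{\otimes p})$.

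Now $A^{\otimes p}$ is equivariantly quasi-isomorphic to $H(A)^{\otimes p}$. Choosing a homogeneous basis of $H(A)$ splits this into a free module and $\dim H(A)$ trivial summands. So the rank is $\dim H(A)$.

For odd $p$ there is one sign to check. The product orientation induces on $F$ its original orientation times a sign $\epsilon$. That sign comes from reordering factors, so it depends only on the index and the parities of the endpoints. Form the product starting from the coherent orientation which has already been multiplied by $\epsilon$. It then induces the original one on $F$. The differential of $A$ changes by a sign depending only on parity, which does not affect $\dim H(A)$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Linear models}
Let $Z$ be a closed manifold, and $\Lambda:Z\to\Lag(W)$ a smooth map. Give $M=T^*Z\times W$ the form $\theta=\theta_{\mathrm{can}}+\theta_W$, where $\theta_W=\frac12\omega(v,\cdot)$. For $v\in\Lambda(z)$, define $\mu_z(v)\in T_z^*Z$ by $\mu_z(v)(\dot z)=\theta_W(\dot v)$, for any curve $(z,v)$ with $v\in\Lambda(z)$. This is well-defined because $\Lambda(z)$ is Lagrangian. Put
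\[
L_0=Z\times W_\R,\qquad L_1=\{(z,-\mu_z(v),v):v\in\Lambda(z)\}.
\]
Both are invariant Lagrangian submanifolds on which $\theta$ vanishes. Suppose that
\begin{equation}\label{eq:proper}
\mu_z(v)\neq0\quad\text{for all }0\neq v\in\Lambda(z)\cap W_\R.
\end{equation}
Then $L_0\cap L_1=Z\times0$ is compact. Convexity holds for an invariant $I$ of contact type at infinity, as in \cite[Section 3.3]{SS}. The fixed locus is $(T^*Z,Z,Z)$, we have $P\simeq Z$, and $\nu=\Lambda$.

\begin{proof}[Proof of Theorem \ref{th:sharp}(a)]
Take $Z=SU(2)$ and $W=\C^2\oplus\overline{\C^2}$, with $G$ acting on both copies of $\C^2$ by the same $p$-th roots of unity. Let $W_\R$ be the diagonal, and $\Lambda(z)$ the graph of $z$. Then $\mu_z(v,zv)$ is, up to sign and the trivialization of $T^*Z$, the moment map of $SU(2)$ at $v\in\C^2$. It vanishes only for $v=0$, so \eqref{eq:proper} holds. The topological assertions are clear, and $HF(L_0^G,L_1^G)\cong H^*(S^3;k)$.

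Take a compactly supported Hamiltonian whose flow, near $Z\times0$, translates the second copy of $\C^2$ by a vector $w\neq0$. Move $L_0$ by that flow for a short time $\delta$. Any intersection point with $L_1$ then lies near $Z\times0$. It would satisfy both $v=0$ and $zv=v+\delta w$, which is impossible. Hence $HF(L_0,L_1)=0$.
\end{proof}

The twisted theory in this example is analogous to the coupled Morse homology of $SU(2)$ in \cite{KM}.

\subsection{Necessity for involutions}

\begin{proof}[Proof of Theorem \ref{th:sharp}(b)]
Let $W=\C^n$, with $g=-1$. For a fixed line $[v]\subset\R^n$, the conditions $v\in\Lambda(z)$ and $\mu_z(v)=0$ have codimension $n+\dim Z$ on the $1$-jet of $\Lambda$. The pairs $(z,[v])$ form a manifold of dimension $n-1+\dim Z$. By jet transversality, a generic $\Lambda$ satisfies \eqref{eq:proper}. So every class occurs.

Now take any example with this fixed locus. If $\nu$ is homologically trivial, we have already proved equality. For the rest, choose the data on $T^*Z$ so that $F$ is the flow category of a Morse--Smale function with a single local maximum $y_0$ \cite{Floer}. By \eqref{eq:compare}, $\rk HF_G=\rk H(m_F;\cE(\overline D))$.

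Invert $q$, and filter by Morse index. The first page of the spectral sequence is the Morse complex over $k((q^{1/2}))$, in which each isolated trajectory is weighted by $q^{r/2}$, with $r$ the rank of $E(\overline D,V)$ there. Setting $q^{1/2}=1$ gives the ordinary Morse complex. By semicontinuity, the second page has dimension at most $\dim H^j(Z;k)$ in each degree $j$. This proves the inequality.

If equality holds, the second page has the same dimensions as $H^*(Z;k)$, and the spectral sequence degenerates. Therefore the subcomplex at $y_0$ gives an injection
\begin{equation}\label{eq:inj}
k[[q^{1/2}]]\longrightarrow H(m_F;\cE(\overline D)).
\end{equation}

Apply Lemma \ref{le:cap} to $\overline D$. Conjugation identifies its bundle $\tilde P$ with the homotopy fibre of $\nu$. Since $G$ acts trivially on $F$, we may take $m_F$ in $C^0(G;-)$. We use the fibration theorem \cite[Theorem A]{BDHO}: the Morse complex with coefficients in the chains on the fibres of a fibration computes the homology of the total space. Thus $(\bigoplus_x\cC_x,\partial+m_F)$ computes $H_*(\tilde P)$, and the subcomplex $\cC_{y_0}$ corresponds to the inclusion of the fibre.

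Let $c$ be a homology class of the fibre which dies in $\tilde P$. It already dies in the complex formed with $\cC^n$, for some $n$. By Lemma \ref{le:cap}(b) and \eqref{eq:inj}, $c$ pairs to zero with the equivariant Euler class of $K$.

The fibre is $\Omega(U/O)\simeq\Z\times BO$. By the family index theorem, $K$ is the universal bundle, up to sign and trivial summands (compare \cite[Section 3.4]{SS}). First take $c$ to be a difference of two points. Since different components of the fibre give different powers of $q^{1/2}$, they lie in different components of $\tilde P$.

Next take $c\in H_j(BO)$, supported in one component of the fibre. We find that $\langle w_j(K),c\rangle=0$. So $w_j(K)$ extends to a class on the corresponding component $\tilde P_0$. These classes generate the ring $H^*(BO;k)$, so $H^*(\tilde P_0)\to H^*(BO)$ is onto. By Leray--Hirsch, $H_*(\tilde P_0)\to H_*(P)$ is onto. That is, $\nu$ is homologically trivial.
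\end{proof}

We can now justify the two examples in the Introduction. Suppose that $p$ is odd and $H^{\mathrm{odd}}(P;k)=0$. Then $\nu$ is zero on $\pi_1$, and the Serre spectral sequence of $\tilde P_0$ degenerates for parity reasons.

For $p=2$ and $P\simeq S^n$ with $n\geq2$, the Wang sequence shows that $\nu$ is homologically trivial exactly when the corresponding bundle on $S^{n-1}$ has $w_{n-1}=0$. This always holds for $n\geq10$ \cite{Milnor}. In the linear models $\nu_\Delta$ is trivial. So the nonzero elements of $\pi_n(U/O)$, for $n\geq10$, give examples covered by Theorem \ref{th:smith} but not by the Smith inequalities of \cite{SS,Large,AHM}.

\section{Cyclic branched covers}

\begin{proof}[Proof of Corollary \ref{co:knots}]
Each $\Sigma_{p^j}(K)$ is a rational homology sphere, and $\Sigma_{p^{j+1}}(K)$ is a $p$-fold cyclic cover of it, branched along $K_{p^j}$. It suffices to treat one such step. Choose a doubly pointed Heegaard diagram of genus $d\geq3$ downstairs. Its preimage is a doubly pointed diagram of genus $pd$ upstairs \cite{Grigsby}. Removing the basepoints gives a free $G$-cover of affine curves $\tilde S\to S$.

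Following \cite{Hen}, take $M=\Sym^{pd}(\tilde S)$, and let $L_0,L_1$ be the Heegaard tori. The fixed locus is $\Sym^d(S)$, with the Heegaard tori of the original diagram. The manifold $M$ is affine, hence convex. It has an exact K\"ahler form which is of product type near the tori (\cite{Perutz}; see also \cite[Section 4.2]{SS}), and averaging makes that form invariant.

The $\alpha$- and $\beta$-curves are linearly independent in homology, so $H^1(M;\R)\to H^1(L_0;\R)\oplus H^1(L_1;\R)$ is onto. We can therefore choose an invariant primitive for which both tori are exact. Their Lie group spin structures are invariant, and provide coherent orientations.

Both symmetric products are homotopy equivalent to skeleta of tori, of dimension at least three \cite{Ong}, so they have $\pi_2=0$. Together with the linear independence of the curves, this shows that the components of both path spaces are simply connected. Hence coherent orientations are unique up to equivalence. The two Floer cohomology groups are then dual to the two knot Floer homology groups over $k$.

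It remains to show that $\nu=\nu_\Delta$. Let $\cR$ be the flat bundle on $S$ of real functions on the fibres of $\tilde S\to S$ with sum zero. The tangent space to a symmetric product at a divisor $\mathfrak d$ is $H^0(\mathcal O_{\mathfrak d}(\mathfrak d))$. By the projection formula, the normal space at $\mathfrak d\in\Sym^d(S)$ is
\[
H^0\big(\mathcal O_{\mathfrak d}(\mathfrak d)\otimes_\R\cR\big).
\]
At a point $\mathfrak d=\sum x_j$ of the $\alpha$-torus, the normal space of the Lagrangian is $\bigoplus_jT_{x_j}\alpha_j\otimes\cR_{x_j}$, and likewise for $\beta$.

These formulae define a complex $G$-bundle with totally real subbundles for any flat bundle $\cR$ whose fibre is the reduced regular representation and whose holonomy commutes with $G$. For odd $p$, the centralizer of $G$ in the orthogonal group of that representation is a torus. Since $\pi_1(S)$ is free, $\cR$ can be deformed through such flat bundles to the trivial one. For the trivial one, the formulae give the normal data of the diagonal in $(\Sym^dS)^p$. Hence $\nu=\nu_\Delta$, and Theorem \ref{th:smith} applies.
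\end{proof}

\begin{thebibliography}{99}
\bibitem{AHM} A. Alishahi, K. Hendricks, C. Y. Mak, \emph{Symmetries of symplectic Khovanov--Rozansky homology}, arXiv:2611.23437.
\bibitem{BL} E. Bao, T. Lawson, \emph{Morse homology and equivariance}, preprint, 2024.
\bibitem{BLM} E. Bao, T. Lawson, C. Y. Mak, \emph{Localization of Lagrangian Floer homology for $\Z_p$-actions}, arXiv:2610.14468.
\bibitem{BC} J.-F. Barraud, O. Cornea, \emph{Lagrangian intersections and the Serre spectral sequence}, Ann. of Math. 166 (2007).
\bibitem{BDHO} J.-F. Barraud, M. Damian, V. Humili\`ere, A. Oancea, \emph{Morse homology with DG coefficients}, arXiv:2308.06104.
\bibitem{CJS} R. Cohen, J. Jones, G. Segal, \emph{Floer's infinite-dimensional Morse theory and homotopy theory}, The Floer memorial volume, Birkh\"auser, 1995.
\bibitem{Floer} A. Floer, \emph{Witten's complex and infinite-dimensional Morse theory}, J. Differential Geom. 30 (1989).
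\bibitem{FH} A. Floer, H. Hofer, \emph{Coherent orientations for periodic orbit problems in symplectic geometry}, Math. Z. 212 (1993).
\bibitem{FHS} A. Floer, H. Hofer, D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995).
\bibitem{Grigsby} J. E. Grigsby, \emph{Knot Floer homology in cyclic branched covers}, Algebr. Geom. Topol. 6 (2006).
\bibitem{Hen} K. Hendricks, \emph{A rank inequality for the knot Floer homology of double branched covers}, Algebr. Geom. Topol. 12 (2012).
\bibitem{KS} M. Khovanov, P. Seidel, \emph{Quivers, Floer cohomology, and braid group actions}, J. Amer. Math. Soc. 15 (2002).
\bibitem{KM} P. Kronheimer, T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge Univ. Press, 2007.
\bibitem{Large} T. Large, \emph{Equivariant Floer theory and double covers of three-manifolds}, arXiv:1910.12119.
\bibitem{Milnor} J. Milnor, \emph{Some consequences of a theorem of Bott}, Ann. of Math. 68 (1958).
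\bibitem{Ong} B. W. Ong, \emph{The homotopy type of the symmetric products of bouquets of circles}, Internat. J. Math. 14 (2003).
\bibitem{Perutz} T. Perutz, \emph{Hamiltonian handleslides for Heegaard Floer homology}, Proceedings of the G\"okova Geometry-Topology Conference 2007.
\bibitem{Rez} S. Rezchikov, \emph{Cyclotomic structures in symplectic topology}, arXiv:2405.18370.
\bibitem{SS} P. Seidel, I. Smith, \emph{Localization for involutions in Floer cohomology}, Geom. Funct. Anal. 20 (2010); arXiv:1002.2648.
\end{thebibliography}
\end{document}
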